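\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\Out}{{\rm Out}}
\newcommand{\cvb}{\overline{cv(F_n)}}
\newcommand{\CVb}{\overline{{\rm CV}(F_n)}}
\newcommand{\ov}{{\rm ov}}
\newcommand{\cD}{\mathcal D}
\renewcommand{\phi}{\varphi}
\parskip=\smallskipamount

\begin{document}
\title[Asymptotically periodic dynamics]{Outer automorphisms have
asymptotically periodic dynamics on compactified Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\geq 2$ there is a number $q\geq 1$ such that for
every $\phi\in\Out(F_n)$, every forward orbit of $\phi^q$ in compactified
Outer space converges. The unprojectivized orbit is asymptotic to a polynomial
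times an exponential times a very small tree. The trees which are contracted
to zero by $\phi$ form a polyhedral cone with at most $3n-4$ extreme rays.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A homeomorphism $\phi$ of a compact space has \emph{asymptotically periodic
dynamics} if there is some $q\geq 1$ such that for every point $x$, the
sequence $\phi^{qk}(x)$ converges as $k\to\infty$. Levitt and Lustig
\cite{LL08} established this property for the action of an automorphism of the
free group $F_n$ on $F_n\cup\partial F_n$. For the action of a mapping class
on the Thurston boundary of Teichm\"uller space, it is a consequence of the
Nielsen--Thurston classification, see \cite{I92}. This article settles the
corresponding problem for Outer space.

An isometric action of $F_n$ on an $\mathbb R$-tree is \emph{very small} if
arc stabilizers are trivial or maximal cyclic and tripod stabilizers are
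trivial. For $n\geq 2$ let $\cvb$ be the space of nontrivial minimal very small
$F_n$-trees. We identify a tree $T$ with its translation length function
$g\mapsto\|g\|_T$. Then $\cvb\cup\{0\}$ is closed in $\mathbb R^{F_n}$, and the
projectivization $\CVb$ of $\cvb$ is the compactification of Outer space
\cite{CM87,CL95,BF94}. The group $\Out(F_n)$ acts by
$\|g\|_{T\phi}=\|\phi(g)\|_T$.

\begin{theorem}\label{main}
Every $\phi\in\Out(F_n)$ acts on $\CVb$ with asymptotically periodic dynamics.
The exponent $q$ can be chosen to depend only on $n$.
\end{theorem}

We also determine the size of the trees along an orbit.

\begin{theorem}\label{rates}
There is a number $q=q(n)$ with the following property. Let
$\phi\in\Out(F_n)$ and $\psi=\phi^q$. For every $T\in\cvb$ there are a number
$\lambda>0$, an integer $p\geq 0$ and a tree $T_\infty\in\cvb$ such that
\[\lim_{k\to\infty}\frac{T\psi^k}{k^p\lambda^k}=T_\infty
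\quad\text{and}\quad T_\infty\psi=\lambda T_\infty .\]
The pair $(\lambda,p)$ belongs to a finite set which only depends on $\phi$,
and $p=0$ if $\lambda<1$.
\end{theorem}

Call a tree $T$ \emph{contracted} by $\phi$ if $\|\phi^k(g)\|_T\to0$ for all
$g\in F_n$. Let $\cD(\phi)\subset\mathbb R^{F_n}$ consist of the contracted
trees in $\cvb$ and the zero function.

\begin{theorem}\label{cone}
The set $\cD(\phi)$ is a convex cone spanned by at most $3n-4$ trees with
dense orbits. Each of these trees is multiplied by a number in $(0,1)$ under
$\phi^{(3n-4)!}$.
\end{theorem}

To our knowledge, Theorem \ref{main} was known only for special automorphisms
or special initial points. For fully irreducible $\phi$ it is the north-south
dynamics theorem of Levitt and Lustig \cite{LL03}, which followed work of
Bestvina, Feighn and Handel \cite{BFH97}. Gupta \cite{Gu18} proved a version
of that theorem in relative Outer space. Cohen and Lustig \cite{CL95} found the
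limits of orbits of Dehn twists in Outer space, and orbits of simplicial trees
under unipotent polynomially growing automorphisms are treated in
\cite{BFH05}. For general $\phi$, the growth of conjugacy classes in free
simplicial trees is described in \cite{L09}. Mutanguha \cite{M24} constructs
limit trees and characterizes the very small trees which are expanded by
$\phi$. The difficulty with an arbitrary initial tree $T$ is that $T$ may
cancel any part of the growth of $\phi$. The limit is then decided by terms
which are bounded or which tend to zero.

Our starting point is the method by which Hamenst\"adt \cite{H12} determines
the boundary of the free factor graph (see also \cite{BR15}). There, boundary
trees are compared by means of a degenerating sequence of simplicial trees. In
the limit one obtains alignment preserving maps from a common tree, and the
remaining freedom is described by Guirardel's finite dimensional cone of
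length measures \cite{G00}. We apply this method to the backward orbit of a
Cayley tree under $\phi$. It shows that any two contracted trees have a common
refinement, and this gives Theorem \ref{cone}. Applied to suitable subgroups,
Theorem \ref{cone} shows in turn that decay under iteration of $\phi$ is
summable. This excludes unbounded sublinear growth, which is the main
obstacle to Theorem \ref{rates}.

Section \ref{trees} lists the facts about trees which we quote. Theorem
\ref{cone} and the summability statement are proved in Section \ref{align}. In
Section \ref{split} we describe the iterates of a path under a completely split
train track map of Feighn and Handel \cite{FH11}. Section \ref{cancel} shows
that the cancellation between such iterates in a very small tree converges,
and Section \ref{growth} finds the asymptotics of their lengths. The proofs of
Theorems \ref{main} and \ref{rates} are completed in Section \ref{final}.

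\section{Very small trees}\label{trees}

We call a tree in $\cvb$ \emph{dense} if it has dense orbits, and we write
$\overline T$ for the metric completion of $T$. An equivariant map between
trees is \emph{alignment preserving} if it maps each segment monotonically
onto a segment. A \emph{length measure} on $T$ is an invariant family of
finite Borel measures on the segments of $T$ which is compatible with
restriction. A non-atomic length measure $\mu$ defines a pseudo-metric on $T$
and hence a quotient tree $T_\mu$. The length function of $T_\mu$ is linear in
$\mu$. We use the following known results.

\begin{enumerate}
\item[(T1)] Every $T\in\cvb$ is a finite graph of actions whose vertex trees
are points or have dense orbits \cite{L94}. Collapsing the vertex trees, or
the edges, gives $T=T_s+T_d$ as length functions. Here $T_s$ is simplicial,
$T_d$ is dense, and either may be zero. A dense tree has trivial arc
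stabilizers \cite[Lemma 4.2]{LL03}.
\item[(T2)] Point stabilizers of a tree in $\cvb$ have rank at most $n$
\cite[Section III]{GL95}.
\item[(T3)] Let $T$ be dense, let $x\in T$ and let $e_1,\dots,e_n$ be a basis
with Cayley tree $U$. Let $\pi:U\to T$ be the linear extension of the orbit
map of $x$, and put $\kappa=\sum_id(x,e_ix)$. Then $\pi([a,b])$ lies in the
$\kappa$-neighborhood of $[\pi a,\pi b]$ for all $a,b\in U$. The basis can be
chosen so that $\kappa$ is arbitrarily small
(\cite[Lemma 3.1]{GJLL98} and \cite[Section 2]{LL03}).
\item[(T4)] A conjugation invariant function $\ell\geq0$ with $\ell(1)=0$ and
$\ell(g^{-1})=\ell(g)$ is the length function of a tree if for all $g,g'$ one
of the following three conditions holds \cite{P91}:
\begin{gather*}
\ell(gg')=\ell(gg'^{-1})\geq\ell(g)+\ell(g'),\\
\ell(gg')=\ell(g)+\ell(g')\geq\ell(gg'^{-1}),\qquad
\ell(gg'^{-1})=\ell(g)+\ell(g')\geq\ell(gg').
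\end{gather*}
If $S,T\in\cvb$ and $S+T$ is a length function, then its minimal tree has
alignment preserving maps onto $S$ and $T$, and its metric is the sum of the
pulled back metrics \cite[Appendix A]{GL17}.
\item[(T5)] A dense tree has at most $3n-4$ ergodic non-atomic length measures
up to scale, and every non-atomic length measure is a sum of these
\cite[Corollary 5.4]{G00}.
\end{enumerate}

We also need three elementary facts about an $\mathbb R$-tree. For every
isometry $g$ and every point $x$,
\begin{equation}\label{length}
\|g\|=\max\{0,\,d(x,g^2x)-d(x,gx)\}.
\end{equation}
The length of the intersection of two segments is
\begin{equation}\label{four}
|[a,b]\cap[a',b']|=\tfrac12\,|d(a,a')+d(b,b')-d(a,b')-d(b,a')|.
\end{equation}
Finally, if the characteristic sets of $g,g'$ are at distance $\delta>0$, then
$\|gg'\|=\|g\|+\|g'\|+2\delta$. Hence by Helly's theorem, if $\|e_i\|$ and
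$\|e_ie_j\|$ are at most $\epsilon$ for all $i,j$, then some point is moved by
at most $2\epsilon$ by each $e_i$.

\section{Alignment preserving maps and contracted trees}\label{align}

In this section we prove Theorem \ref{cone} and derive the summability
statement. Fix $\phi\in\Out(F_n)$, a representative $\Phi\in{\rm Aut}(F_n)$
and a basis $e_1,\dots,e_n$.

\begin{lemma}\label{sum}
Every contracted tree is dense, and $\cD(\phi)$ is closed under addition.
\end{lemma}
\begin{proof}
Let $T$ be contracted. The nonzero translation lengths in $T_s$ are bounded
from below. So for large $k$, all elements $\Phi^k(e_i)$ and $\Phi^k(e_ie_j)$
are elliptic in $T_s$. Thus $T_s=0$ and $T$ is dense.

Let $U_k$ be the Cayley tree of the basis $\Phi^k(e_1),\dots,\Phi^k(e_n)$. It
does not depend on $T$. By the last remark of Section \ref{trees}, there are
maps $\pi_k:U_k\to T$ as in (T3) whose constants $\kappa_k$ tend to zero. Cut
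a fundamental domain of the axis in $U_k$ of an element $g\neq1$ into at most
four segments. By (T3) and (\ref{length}), the distances in $T$ between the
images of their endpoints add up to $\|g\|_T+O(\kappa_k)$.

Let $g,g'\neq1$. Suppose first that their axes in $U_k$ are disjoint, with
bridge $[o,o']$. Each of $gg'$ and $gg'^{-1}$ then has a fundamental domain
which consists of translates of $[o,go]$ and $[o',g'o']$ and two translates of
$[o,o']$. Therefore
\[\|gg'^{\pm1}\|_T=\|g\|_T+\|g'\|_T+2d(\pi_ko,\pi_ko')+O(\kappa_k).\]
Now suppose that the axes share a vertex $o$. The triangle inequality at
$\pi_ko$ gives
\[\|gg'^{\pm1}\|_T\leq\|g\|_T+\|g'\|_T+O(\kappa_k).\]
Read from $o$, the words $g,g'$ are cyclically reduced, and so is the
concatenation $gg'^{\pm1}$ for at least one sign. For this sign, equality holds
up to $O(\kappa_k)$.

One of these three configurations occurs for infinitely many $k$, and the
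choice does not involve $T$. So for each pair $g,g'$, one and the same
condition in (T4) holds for all of $\cD(\phi)$. Each condition is preserved by
sums. Thus for contracted $S,T$, the sum $S+T$ is a tree with alignment
preserving maps onto $S$ and $T$. Each of its arcs has a non-degenerate image
in $S$ or in $T$, so its arc stabilizers are trivial. Hence it is very small,
and it is contracted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
Assume that $\cD(\phi)\neq\{0\}$. By (T5), we can choose a contracted tree $S$
whose Lebesgue measure has the largest possible number $r\leq3n-4$ of ergodic
components. Let $\mu_1,\dots,\mu_r$ be these components, and let $\ell_i$ be
the length function of $S_{\mu_i}$.

Let $\mu=\sum c_i\mu_i\neq0$ with $c_i\geq0$. The map $S\to S_\mu$ is Lipschitz
and alignment preserving. An element which fixes two points of $S_\mu$ fixes
the bridge between their preimages, so $S_\mu$ has trivial arc stabilizers.
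Therefore $\sum c_i\ell_i\in\cD(\phi)$.

Conversely, let $T$ be contracted and let $U=S+T\in\cD(\phi)$. The measures
$\mu_i$ pull back to $r$ mutually singular nonzero length measures on $U$, each
bounded by the Lebesgue measure of $U$. By maximality of $r$, these are up to
scale all the ergodic components of that measure. The pullback of the Lebesgue
measure of $T$ is also bounded by the Lebesgue measure of $U$. So it is a
nonnegative combination of the pullbacks of the $\mu_i$, and
$T=\sum c_i\ell_i$.

Thus $\cD(\phi)$ is a finitely generated cone of nonnegative functions. It is
spanned by its extreme rays, of which there are at most $r$. The linear
bijection $\phi$ of $\cD(\phi)$ permutes these rays, and hence
$\phi^{(3n-4)!}$ preserves each of them. It scales each by a factor smaller
than one because the trees are contracted.
\end{proof}

In particular, translation lengths in a contracted tree decay exponentially.
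The next proposition extends this to a single element of an arbitrary dense
tree.

\begin{proposition}\label{summable}
Let $T$ be dense, $x\in\overline T$, $\Phi\in{\rm Aut}(F_n)$ and
$\gamma\in F_n$. If $d(x,\Phi^k(\gamma)x)\to0$, then
$\sum_{k\geq0}d(x,\Phi^k(\gamma)x)<\infty$.
\end{proposition}
\begin{proof}
We may assume that $\gamma\neq1$. Let $\hat F=F_n*\langle t\rangle$ and extend
$\Phi$ by $\Phi(t)=t$. Glue copies of $\overline T$ in the pattern of this free
product so that $t$ fixes $x$. The result is an $\hat F$-tree
$\hat T\supset\overline T$ with trivial arc stabilizers. For $g\in\hat F$, the
element $\Phi^k(gtg^{-1})$ has the unique fixed point $\Phi^k(g)x$. Hence
\begin{equation}\label{pointed}
\|\Phi^k(tgtg^{-1})\|_{\hat T}=2d(x,\Phi^k(g)x).
\end{equation}
The set
\[P=\{g\in\hat F\mid d(x,\Phi^k(g)x)\to0\}\]
is a subgroup with $\Phi(P)=P$ which contains $t$ and $\gamma$. We claim that
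$P$ is finitely generated.

The intersection of a chain of subgroups of rank at most $n+1$ has rank at
most $n+1$. This goes back to Takahasi \cite{T51}: a finite connected subgraph
of the covering of a rose defined by the intersection embeds into the covering
defined by some member of the chain. By Zorn's lemma, there is a subgroup $H$
which is minimal among the subgroups of rank at most $n+1$ containing $P$.

Suppose that $H\neq P$. Apply (\ref{pointed}) to some $g\in H-P$. It shows that
the length functions $\|\Phi^k(\cdot)\|_{\hat T}$ do not tend to zero on $H$.
By compactness, a subsequence of them, divided by numbers which are bounded
away from zero, converges to a nontrivial minimal very small $H$-tree $Y$.
Every element of $P$ is elliptic in $Y$. The group $\langle t,\gamma\rangle$ is
not cyclic, so it fixes a unique point $y\in Y$. For $g\in P$ the group
$\langle t,\gamma,g\rangle$ has a fixed point, which must be $y$. Thus $P$ lies
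in the stabilizer of $y$. This is a proper subgroup of $H$, and by (T2) its
rank is at most $n+1$. This contradicts minimality, and so $P=H$.

If $P$ has a fixed point in $\hat T$, then this point is $x$ and there is
nothing to prove. Otherwise the minimal $P$-invariant subtree of $\hat T$ is
very small and is contracted by $\Phi|_P$. By Theorem \ref{cone} for the free
group $P$, the left hand side of (\ref{pointed}) decays exponentially for
$g=\gamma$.
\end{proof}

\section{Split paths}\label{split}

We now describe the iterates of a path under a train track map. There is a
number $K_n$ such that $\phi^{K_n}$ is rotationless for every
$\phi\in\Out(F_n)$, and a rotationless element is represented by a completely
split train track map $f:G\to G$ \cite[Lemma 4.42, Theorem 4.28]{FH11}. Fix
such a map, with its invariant filtration $G_1\subset G_2\subset\dots\subset G$.
The \emph{strata} are the closures of the sets $G_r-G_{r-1}$.

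Paths are reduced edge paths, $\bar\alpha$ is the reverse of $\alpha$, and
$f_\#(\alpha)$ is the reduction of $f(\alpha)$. A path is \emph{Nielsen} if
$f_\#(\alpha)=\alpha$. A decomposition $\alpha_1\cdot\ldots\cdot\alpha_j$ is a
\emph{splitting} if for all $k$ the paths $f^k_\#(\alpha_i)$ concatenate without
cancellation. We need the following properties of $f$, see
\cite[Sections 3 and 4]{FH11} and \cite[Part I, Section 1.5]{HM20}.

\begin{enumerate}
\item[(C1)] Each stratum is a zero stratum, or an \emph{EG stratum} whose
transition matrix is primitive with leading eigenvalue greater than one, or a
single \emph{NEG edge} $E$. An NEG edge is fixed, or it has a preferred
orientation for which $f(E)=E\cdot u$, with $u$ a closed path in the preceding
filtration element. If $u$ is Nielsen, then $E$ is called \emph{linear}.
\item[(C2)] A \emph{term} is an EG or NEG edge, a nontrivial Nielsen path, an
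exceptional path or a taken connecting path, in either orientation. An
exceptional path has the form $Ew^i\bar E'$, where $E,E'$ are linear edges and
$w$ is a closed Nielsen path below both. Its iterates are $Ew^{i+km}\bar E'$
for some $m\neq0$. A connecting path lies in a zero stratum, and its image lies
in the preceding filtration element.
\item[(C3)] Call a path \emph{split} if it has a splitting into terms. The map
$f_\#$ takes split paths to split paths, and the paths $u$ in (C1) are split.
For an EG edge $E$, each term of $f(E)$ is an edge of the same stratum or lies
below this stratum, and the first and last terms are of the first kind. Every
circuit has an iterate which is represented by a closed split path $\sigma$
such that $\sigma\cdot\sigma$ is a splitting.
\item[(C4)] Certain periodic vertices are called \emph{principal}. A principal
vertex is fixed, and so is each periodic direction at it. Endpoints of NEG
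edges and of nontrivial Nielsen paths are principal. A periodic vertex which
is not principal has exactly two periodic directions, both in an EG stratum.
\end{enumerate}

A vertex is \emph{eventually principal} if one of its iterates is principal.
A term is \emph{twisting} if it is a linear edge or an exceptional path, and it
is \emph{slow} if it is twisting or Nielsen. The image of a twisting term splits
into one twisting term and Nielsen terms. An oriented edge is \emph{leading} if
it is an EG edge with periodic initial direction, or a non-fixed non-linear NEG
edge with its preferred orientation.

\begin{lemma}\label{normal}
Let $\alpha$ be a split path whose initial vertex is eventually principal. Then
some iterate of $\alpha$ splits as $\sigma\cdot\beta$, where $\sigma$ is a
possibly empty concatenation of slow terms, $\beta$ is split or empty, and one
of the following holds.
\begin{enumerate}
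\item[(a)] $\beta$ is empty.
\item[(b)] The first term of $\beta$ is a leading edge.
\item[(c)] $\sigma$ contains at least three twisting terms.
\end{enumerate}
\end{lemma}
\begin{proof}
Each alternative persists under iteration. We use induction on the smallest
$r$ with $\alpha\subset G_r$. Endpoints of slow terms are principal. By looking
at the first term of $\alpha$ for which (a) fails, we may therefore assume that
$\alpha$ is a single term.

Slow terms satisfy (a), and EG edges and leading NEG edges satisfy (b). For a
connecting path, apply the induction hypothesis to its image. There remains
$\alpha=\bar E$, where $f(E)=E\cdot u$ and $u$ is not Nielsen. In this case
\[f^j_\#(\bar E)=f^{j-1}_\#(\bar u)\cdot f^{j-2}_\#(\bar u)\cdot\ldots\cdot
\bar u\cdot\bar E.\]
The induction hypothesis applies to $\bar u$. If $\bar u$ satisfies (b) or (c),
then so does $\bar E$. The map $f_\#$ is injective on loops based at a fixed
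vertex, so no iterate of $\bar u$ is Nielsen. Thus if $\bar u$ satisfies (a),
then each high iterate of $\bar u$ contains a twisting term, and $\bar E$
satisfies (c).
\end{proof}

If $E$ is a leading edge whose initial direction has period $N$, then the paths
$f_\#^{Nk}(E)$ increase to a ray. We call it the \emph{eigenray} of $E$. There
are finitely many eigenrays. Let $\tilde G$ be the universal covering of $G$.

\begin{lemma}\label{aperiodic}
The endpoint of a lift of an eigenray to $\tilde G$ is not fixed by any
nontrivial element of $F_n$.
\end{lemma}
\begin{proof}
Let $\tilde f$ be the lift of $f^N$ which fixes the initial vertex of the lifted
ray, and let $\Phi$ be the corresponding automorphism. The endpoints $b_k$ of
the lifts of $f_\#^{Nk}(E)$ satisfy $\tilde f(b_k)=b_{k+1}$. So $\Phi$ fixes the
endpoint of the ray. Suppose that this endpoint is $c^\infty$, where $c$ is not
a proper power. Then $\Phi(c)=c$, so $\tilde f$ commutes with $c$ and the
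distances between $b_k$ and $b_{k+1}$ are bounded.

For an EG edge this contradicts exponential growth. For an NEG edge, the
distances are the lengths of the paths $f^k_\#(u)$. These are unbounded by Lemma
\ref{normal}, since no iterate of $u$ is Nielsen.
\end{proof}

Call a sequence $(y_k)$ of vertices of $\tilde G$ \emph{tame} if the following
holds for every subgroup $C<F_n$ which is trivial or maximal cyclic. There are
$c_k\in C$ such that $(c_ky_k)$ is eventually constant or converges to a point
of $\partial\tilde G-\partial C$. By Lemma \ref{aperiodic}, every sequence which
converges to the endpoint of a lifted eigenray is tame.

\begin{lemma}\label{tame}
Let $\alpha$ be a split path with initial vertex $v$.
\begin{enumerate}
\item Suppose that $v$ is eventually principal, and let $o$ be a lift of its
principal iterate. For large $k$, let $y_k$ be the endpoint of the lift of
$f^k_\#(\alpha)$ which starts at $o$. Then $(y_k)$ is tame.
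\item Suppose that $v$ is not eventually principal, or that $\alpha$ is an EG
edge. Then for large $k$, the path $f^k_\#(\alpha)$ begins with a leading EG edge.
It shares with the eigenray of this edge an initial segment whose length tends
to infinity.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that $\alpha=\sigma\cdot\beta$ is as in Lemma \ref{normal}.
The lifts of the iterates of a twisting term which start at a given vertex end
at the vertices $c^kb$, for some vertex $b$ and some $c\in F_n-\{1\}$. For large
$k$ they meet the axis of $c$. They also contain a lift of a linear edge which
is not on this axis, because $c$ is represented by a loop below that edge.

Fix $C$, and remove the terms of $\sigma$ one at a time, moving the base vertex
accordingly. Removing a Nielsen term does not change $y_k$. Removing a twisting
term with $c\in C$ changes $y_k$ by an element of $C$. If we meet a twisting term
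with $c\notin C$, then the current sequence converges to
$c^\infty\notin\partial C$ and we are done.

Suppose that all of $\sigma$ is removed. In case (a) the remaining sequence is
constant, and in case (b) it converges to the endpoint of a lifted eigenray.
Case (c) cannot occur. Indeed, for large $k$ the iterates of three twisting
terms would meet the axis of $C$ in the lift of $f^k_\#(\alpha)$. The middle one
would then be contained in this axis, which is impossible.

(2) In the first case, (C4) shows that the first term of each iterate is an EG
edge or a connecting path. Applying $f$ to a connecting path lowers the stratum,
and the image of an EG edge begins with an edge of the same stratum. So in both
cases, some iterate of $\alpha$ begins with a leading EG edge. The claim follows
from the definition of an eigenray.
\end{proof}

\section{Cancellation}\label{cancel}

Throughout this section and the next, $T\in\cvb$ is dense or simplicial. Fix an
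equivariant map $h:\tilde G\to T$ which is linear on edges. If $T$ is
simplicial, we require that $h$ maps vertices to vertices. For a segment
$I=[a,b]$ between vertices of $\tilde G$, write $h_\#I=[ha,hb]$. The
\emph{overlap} $\ov(I,J)$ of two such segments is the length of
$h_\#I\cap h_\#J$. We show that the overlap between the iterates of adjacent
split paths converges.

Suppose that $T$ is simplicial. For an edge $e$ of $T$, let $K_e\subset\tilde G$
be the convex hull of the preimage of the midpoint of $e$. If $e\subset h_\#I$,
then $I$ meets $K_e$. The stabilizer $C$ of $e$ acts cocompactly on $K_e$, so
$\partial K_e=\partial C$. The pairs $(e,o)$ with $o$ a vertex of $K_e$ fall into
finitely many orbits. Hence each vertex lies in only finitely many of the sets
$K_e$.

\begin{lemma}\label{bridge}
Let $\epsilon>0$, and let $I,J$ be disjoint segments in $\tilde G$.
\begin{enumerate}
\item If $T$ is dense, then $\ov(I,J)<\epsilon$ as soon as the distance between
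$I$ and $J$ exceeds a number depending only on $h$ and $\epsilon$.
\item In both cases there is some $k_0=k_0(h,\epsilon)$ such that
$\ov(I,J)<\epsilon$ whenever the bridge between $I$ and $J$ contains a lift of
$f^k_\#(E)$, for an EG edge $E$ and some $k\geq k_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose $\pi:U\to T$ as in (T3) with $\kappa<\epsilon/6$. Since orbits are
dense, there is an equivariant map $\iota$ from the vertices of $\tilde G$ to the
vertices of $U$ with $d(\pi\iota y,hy)\leq\kappa$ for all $y$. This map is a
quasi-isometry. So if $I=[a,b]$ and $J=[a',b']$ are far apart, then
$[\iota a,\iota b]$ and $[\iota a',\iota b']$ are disjoint.

Let $z$ be a point on the bridge between these two segments. For $y\in\{a,b\}$
and $y'\in\{a',b'\}$, (T3) gives
\[0\leq d(\pi\iota y,\pi z)+d(\pi z,\pi\iota y')
-d(\pi\iota y,\pi\iota y')\leq2\kappa.\]
Inserting this into (\ref{four}) yields $\ov(I,J)\leq6\kappa$.

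(2) For dense $T$ this follows from (1). If $T$ is simplicial and $\ov(I,J)>0$,
then some $K_e$ meets both $I$ and $J$ and hence contains the bridge. Suppose
that this happens for arbitrarily large $k$. By Lemma \ref{tame}(2), there is a
lifted eigenray each of whose initial segments lies in some $K_e$. Only finitely
many of the sets $K_e$ contain its initial vertex, so one of them contains the
whole ray. This contradicts Lemma \ref{aperiodic}.
\end{proof}

The \emph{center} of three points in a tree is the common point of the three
segments between them.

\begin{lemma}\label{center}
Let $(y_k)$ and $(z_k)$ be tame sequences, and let $o$ be a vertex with
$o\in[y_k,z_k]$ for all $k$. Then the center of $ho,hy_k,hz_k$ converges in
$\overline T$. If $T$ is simplicial, then it is eventually constant.
\end{lemma}
\begin{proof}
Let $T$ be dense. Replacing $y_k$ by $y_l$ moves the center by
$\ov([y_k,y_l],[o,z_k])$. Apply the definition of tameness with $C$ trivial. For
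large $k,l$, the segment $[y_k,y_l]$ is a point or is far away from $[o,z_k]$. So
the overlap is small by Lemma \ref{bridge}(1). The same argument applies to the
replacement of $z_k$ by $z_l$, and the centers form a Cauchy sequence.

Let $T$ be simplicial. The segment from $ho$ to the center consists of the edges
$e$ which separate $ho$ from both $hy_k$ and $hz_k$. Such an edge satisfies
$o\in K_e$, so there are only finitely many candidates. Fix one, with stabilizer
$C$, and choose $c_k\in C$ as in the definition of tameness for $(y_k)$. For large
$k,l$, the segment $[c_ky_k,c_ly_l]$ is a point or misses $K_e$. The group $C$
preserves the two sides of $e$. Hence $hy_k$ eventually stays on one side of $e$,
and the same is true of $hz_k$.
\end{proof}

We now define a correction $\eta(v)\geq0$ for each vertex $v$ of $G$. Let $v$ be
periodic but not principal, with lift $o$. Choose sequences $(y_k),(z_k)$ which
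converge to the endpoints of the two lifted eigenrays at $o$, and put
\[\eta(v)=\lim_{k\to\infty}\ov([o,y_k],[o,z_k]).\]
The limit exists by Lemma \ref{center}. Interleaving two choices of sequences
shows that it does not depend on the choice. For all other vertices put
$\eta(v)=0$.

For a path $\alpha$ from $v$ to $v'$, let $L_k(\alpha)$ be the length of $h_\#I$,
where $I$ is a lift of $f^k_\#(\alpha)$. Define
\[a_k(\alpha)=L_k(\alpha)-\eta(f^kv)-\eta(f^kv').\]
Then $a_{k+1}(\alpha)=a_k(f_\#\alpha)$ and $a_k(\bar\alpha)=a_k(\alpha)$. The
numbers $a_k(\alpha)$ are bounded from below, and $a_k(\alpha)=L_k(\alpha)$ if
$v,v'$ are principal.

\begin{proposition}\label{defect}
If $\alpha,\beta$ are split paths and $\alpha\cdot\beta$ is a splitting, then
\[D_k(\alpha,\beta)=a_k(\alpha)+a_k(\beta)-a_k(\alpha\cdot\beta)\]
converges to a finite limit.
\end{proposition}
\begin{proof}
Let $v$ be the initial vertex of $\beta$. Let $I_k,J_k$ be adjacent lifts of
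$f^k_\#(\alpha)$ and $f^k_\#(\beta)$. Then
\begin{equation}\label{defectformula}
\tfrac12D_k(\alpha,\beta)=\ov(I_k,J_k)-\eta(f^kv).
\end{equation}
If $v$ is eventually principal, the claim follows from Lemma \ref{tame}(1) for
$\bar\alpha$ and $\beta$ and from Lemma \ref{center}. Otherwise, for large $k$ the
paths $f^k_\#(\bar\alpha)$ and $f^k_\#(\beta)$ start in distinct directions at the
periodic vertex $f^kv$. By Lemma \ref{tame}(2), they follow the two eigenrays at
this vertex for a length which tends to infinity. So (\ref{defectformula}) tends
to zero.
\end{proof}

\section{Growth}\label{growth}

Call a sequence \emph{regular} if it converges to a finite limit, or if it is
asymptotic to $ck^p\lambda^k$, where $c>0$, $\lambda\geq1$, $p\geq0$ is an integer
and $(\lambda,p)\neq(1,0)$. Its \emph{rate} is $(1,0)$ in the first case and
$(\lambda,p)$ in the second. We order rates lexicographically. A regular sequence
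is bounded from below, and a sum of regular sequences is regular.

The aim of this section is to show that $a_k(\alpha)$ is regular for every split
path $\alpha$. We first treat the two borderline cases.

\begin{lemma}\label{boundedEG}
If $E$ is an EG edge and $a_k(E)$ is bounded, then $a_k(E)$ converges.
\end{lemma}
\begin{proof}
Let $B=\sup_kL_k(E)$. By primitivity, some iterate of $E$ contains $E$ or $\bar E$
as a term at least three times. Up to orientation, this iterate splits as
$\alpha\cdot E\cdot\beta$, where each of the split paths $\alpha,\beta$ has an EG
edge as a term.

Let $X,Y,Z$ be consecutive lifts of $f^k_\#(\alpha)$, $f^k_\#(E)$, $f^k_\#(\beta)$.
Let $\delta_k\geq0$ be the length of the set
\[A=h_\#Y-(h_\#X\cup h_\#Z).\]
By Lemma \ref{bridge}(2) we have $\ov(X,Z)\to0$. Inclusion and exclusion together
with (\ref{defectformula}) give
\[a_k(E)=\delta_k+\tfrac12D_k(\alpha,E)+\tfrac12D_k(E,\beta)+o(1).\]
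By Proposition \ref{defect}, it suffices to show that $\delta_k\to0$.

Fix $N\geq1$. By primitivity again, for some $j$ the splitting of $f^j_\#(E)$
contains $N$ non-overlapping copies of $\alpha\cdot E\cdot\beta$ or its reverse.
Let $I$ be a lift of $f^{k+j}_\#(E)$. The copies determine $N$ translates
$A_1,\dots,A_N$ of $A$.

For one copy, decompose $I$ into consecutive segments $I^-,X,Y,Z,I^+$. Up to
finitely many points, $h_\#I$ is the symmetric difference of the images of these
five segments under $h_\#$. The bridges from $Y$ to $I^-$ and to $I^+$ are $X$ and
$Z$. So Lemma \ref{bridge}(2) gives $\ov(Y,I^\pm)\to0$. Hence each $A_i$ lies in
$h_\#I$ up to a set of length $o(1)$. The same lemma shows that $A_i\cap A_{i'}$
has length $o(1)$ for $i\neq i'$. Therefore
\[N\delta_k\leq L_{k+j}(E)+o(1)\leq B+o(1).\]
As $N$ was arbitrary, $\delta_k\to0$.
\end{proof}

\begin{lemma}\label{boundedNEG}
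Let $E$ be an NEG edge with $f(E)=E\cdot u$. If $a_{k+1}(E)-a_k(E)\to0$, then
$a_k(E)$ converges to a finite limit.
\end{lemma}
\begin{proof}
Let $[b,o]$ be a lift of $E$. Use $o$ to identify $F_n$ with the fundamental group
of $G$ based at the terminal vertex of $E$. Let $\Phi$ be the automorphism induced
by $f$, and let $\gamma$ be the class of $u$. The lift of $f^k_\#(E)$ which starts
at $b$ ends at $o_k=\gamma_ko$, where
\[\gamma_k=\gamma\,\Phi(\gamma)\cdots\Phi^{k-1}(\gamma).\]
Let $x_k$ be the center of $hb,ho_k,ho_{k+1}$. Then $\gamma_k^{-1}x_k$ is the center
of the images under $h$ of $\gamma_k^{-1}b$, $o$ and $\Phi^k(\gamma)o$. The first
and the last of these vertices are the endpoints of the lifts of $f^k_\#(\bar E)$
and $f^k_\#(u)$ which start at $o$. By Lemmas \ref{tame}(1) and \ref{center}, the
points $\gamma_k^{-1}x_k$ converge to some $x\in\overline T$. Hence
$d(x_k,\gamma_kx)\to0$ and
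\begin{equation}\label{position}
a_k(E)=d(hb,x_k)+d(x_k,ho_k)=d(hb,x_k)+d(x,ho)+o(1).
\end{equation}

Both $x_k$ and $x_{k+1}$ lie on the segment $[hb,ho_{k+1}]$. So (\ref{position})
and the hypothesis give $d(x_k,x_{k+1})\to0$, and therefore
\[d(x,\Phi^k(\gamma)x)=d(\gamma_kx,\gamma_{k+1}x)\to0.\]
These distances are summable. For dense $T$ this is Proposition \ref{summable}.
For simplicial $T$ the point $x$ is a vertex, and they are eventually zero. Thus
$\gamma_kx$ converges in $\overline T$, and so does $x_k$. Now apply
(\ref{position}).
\end{proof}

\begin{proposition}\label{regular}
For every split path $\alpha$, the sequence $a_k(\alpha)$ is regular. Its rate
belongs to a finite set which only depends on $f$.
\end{proposition}
\begin{proof}
We use induction on the smallest $r$ with $\alpha\subset G_r$. The argument will
show that the rate $(\lambda,p)$ satisfies $p\leq r$, and that $\lambda$ is one or
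the leading eigenvalue of an EG stratum. By Proposition \ref{defect}, it suffices
to consider a single term. For a Nielsen path the sequence is constant. For a
connecting path, apply the induction hypothesis to its image.

{\sl Twisting terms.} Here $a_k(\alpha)=d(x,c^kx')$ for some $x,x'\in T$ and some
$c\neq1$. If $c$ is hyperbolic, this is asymptotic to $k\|c\|_T$. If $c$ is
elliptic, let $y,y'$ be the projections of $x,x'$ to its fixed point set. Then
\[d(x,c^kx')=d(x,y)+d(y,y')+d(y',x'),\]
unless $y=y'$ and $c^k$ maps the germ of $[y,x']$ to the germ of $[y,x]$. This
happens for at most one $k$, since in a very small tree the nontrivial powers of
$c$ fix the same arcs as $c$. So the sequence is eventually constant.

{\sl Other NEG edges.} If $f(E)=E\cdot u$, then the increments
\[a_{k+1}(E)-a_k(E)=a_k(u)-D_k(E,u)\]
are regular by induction. If they are unbounded with rate $(\lambda,p)$, then
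summation shows that $a_k(E)$ is regular, with rate $(\lambda,p)$ for $\lambda>1$
and rate $(1,p+1)$ for $\lambda=1$. Otherwise they converge to some $c$, and
$c\geq0$ since $a_k(E)\geq0$. If $c>0$, then $a_k(E)\sim ck$. If $c=0$, then
$a_k(E)$ converges by Lemma \ref{boundedNEG}.

{\sl EG edges.} Let $\xi_k$ be the vector of the numbers $a_k(E)$, where $E$ runs
through an EG stratum. Let $M$ be the transition matrix, with leading eigenvalue
$\lambda>1$. Then $(M/\lambda)^k$ converges to a positive matrix $\Pi$ of rank one.
By (C3) and Proposition \ref{defect},
\[\xi_{k+1}=M\xi_k+\rho_k,\qquad\text{so}\qquad
\xi_k=M^k\xi_0+\sum_{j<k}M^{k-1-j}\rho_j,\]
where the entries of $\rho_k$ are regular by induction. Let $(\mu,p)$ be the
largest of their rates.

If $\mu\geq\lambda$, then $\rho_k/(k^p\mu^k)$ converges to a nonzero nonnegative
vector $\rho$. We obtain
\[\frac{\xi_k}{k^p\mu^k}\to\sum_{i\geq0}\frac{M^i\rho}{\mu^{i+1}}
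\quad\text{if }\mu>\lambda,\qquad
\frac{\xi_k}{k^{p+1}\lambda^k}\to\frac{\Pi\rho}{(p+1)\lambda}
\quad\text{if }\mu=\lambda.\]
Both limits are positive vectors.

If $\mu<\lambda$, then $\xi_k/\lambda^k$ converges to a vector in the image of
$\Pi$. Since the entries of $\xi_k$ are bounded from below, this vector is
positive or zero. If it is positive, we are done. If it is zero, let $w$ be a
positive left eigenvector of $M$ for $\lambda$. Then
\[w\xi_k=-\sum_{j\geq0}\lambda^{-j-1}\,w\rho_{k+j}.\]
The entries of $\rho_k$ are bounded from below, so $w\xi_k$ is bounded from above.
Hence every entry of $\xi_k$ is bounded, and it converges by Lemma
\ref{boundedEG}.
\end{proof}

\section{Orbits in compactified Outer space}\label{final}

It remains to pass from paths to conjugacy classes and to arbitrary trees.

\begin{proposition}\label{classes}
Let $\psi\in\Out(F_n)$ be rotationless. For all $T\in\cvb$ and $g\in F_n$, the
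sequence $\|\psi^k(g)\|_T$ is regular. Its rate belongs to a finite set which only
depends on $\psi$.
\end{proposition}
\begin{proof}
By (T1), we may assume that $T$ is dense or simplicial. Represent $\psi$ by a map
$f$ as in Section \ref{split}, and let $g\neq1$. After replacing $g$ by an iterate,
(C3) provides a closed split path $\sigma$ representing $g$ such that
$\sigma\cdot\sigma$ is a splitting. The paths $\sigma$ and $\sigma\cdot\sigma$ have
the same endpoints. So by (\ref{length}),
\[\|\psi^k(g)\|_T=\max\{0,\,L_k(\sigma\cdot\sigma)-L_k(\sigma)\}
=\max\{0,\,a_k(\sigma)-D_k(\sigma,\sigma)\}.\]
The claim follows from Propositions \ref{defect} and \ref{regular}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rates}]
Put $q=K_n\,(3n-4)!$ and $\psi_0=\phi^{K_n}$. Thus $\psi=\psi_0^{(3n-4)!}$. Let
$T\in\cvb$.

Suppose first that $T$ is not contracted by $\psi_0$. By Proposition
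\ref{classes}, there is a largest rate $(\lambda_0,p)$ among the sequences
$\|\psi_0^k(g)\|_T$ with $g\in F_n$. Then $T\psi_0^k/(k^p\lambda_0^k)$ converges
pointwise. The limit is nonzero: if $(\lambda_0,p)\neq(1,0)$ this is because the
rate is attained, and otherwise it is because $T$ is not contracted. So the limit
lies in $\cvb$. Restricting to multiples of $(3n-4)!$ gives the required limit for
$\psi$, with $\lambda=\lambda_0^{(3n-4)!}\geq1$.

Now suppose that $T$ is contracted by $\psi_0$. By Theorem \ref{cone} we have
$T=\sum c_iT_i$, where $c_i\geq0$ and $T_i\psi=\theta_iT_i$ with $0<\theta_i<1$. The
numbers $\theta_i$ do not depend on $T$. Let $\lambda$ be the largest $\theta_i$
with $c_i>0$. Then $T\psi^k/\lambda^k$ converges to the tree
$\sum_{\theta_i=\lambda}c_iT_i$.

In both cases, replacing $k$ by $k+1$ shows that $T_\infty\psi=\lambda T_\infty$.
This proves Theorem \ref{rates}, and Theorem \ref{main} follows by
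projectivization.
\end{proof}

\begin{corollary}
Let $\phi\in\Out(F_n)$. Every recurrent point of $\phi$ in $\CVb$ is fixed by
$\phi^{q(n)}$. In particular, the periods of periodic points are bounded in terms
of $n$ alone. Every $\phi$-invariant Borel probability measure on $\CVb$ is
supported on the fixed point set of $\phi^{q(n)}$, and the topological entropy of
$\phi$ is zero.
\end{corollary}
\begin{proof}
By Theorem \ref{main}, every accumulation point of a forward orbit of $\phi$ is
fixed by $\phi^{q(n)}$. The statements on measures and entropy follow from the
Poincar\'e recurrence theorem and the variational principle.
\end{proof}

\noindent{\bf Example:} The following construction shows that a dense tree may
cancel all exponential growth of $\phi$ without being contracted. Let
$F_n=A*\langle t\rangle$ with $n\geq4$. Let $\Phi$ fix $t$ and restrict to an
atoroidal fully irreducible automorphism of $A$. The repelling tree $S$ of
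$\Phi|_A$ is free and dense. There is a homothety $H$ of $\overline S$ of ratio
smaller than one with $Hg=\Phi(g)H$ for all $g\in A$ \cite{LL03}. Let $x_0$ be its
fixed point. Choose $x\in S-\{x_0\}$, and form an $F_n$-tree $T$ from copies of $S$
by letting $t$ fix $x$.

For $g\in A-\{1\}$ we have $d(x_0,\Phi^k(g)x_0)\to0$, and so $\|\Phi^k(g)\|_T\to0$.
The length of the intersection of $[x_0,x]$ with its image under $\Phi^k(g)$ tends
to zero as well. Otherwise two distinct iterates of $g$ would have a commutator
which fixes an arc. They would then commute, although $\Phi|_A$ is atoroidal.
Consequently
\[\|\Phi^k(tgtg^{-1})\|_T=2d(x,\Phi^k(g)x)\to4d(x,x_0)>0.\]

\end{document}
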